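\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ii}{\sqrt{-1}\,}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Stab}{Stab}

\title[Cubic and higher differentials as stability conditions]{Cubic and higher polynomial differentials\\ as stability conditions}
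\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cluster algebra; Stability condition; Cubic differential; Web}

\begin{document}

\begin{abstract}
For a simply-laced Dynkin diagram $\Delta$ with Coxeter number $h\geq 3$, we consider the $3$-Calabi--Yau category of the quiver $\Delta\boxtimes A_{m-1}$. We show that every polynomial $h$-differential $P(z)\,dz^h$ of degree $m$ with simple zeros defines a Bridgeland stability condition on this category. It satisfies the support property, and its central charge is given by the periods of the spectral curve. These stability conditions fill out a connected component of a linear slice of the stability manifold. This is a higher-rank version of the Bridgeland--Smith theorem for polynomial differentials. The case $\Delta=A_2$ relates cubic differentials to the cluster algebras of $\mathfrak{sl}_3$-webs on polygons, including those of infinite mutation type. The proof attaches a tropical point of the cluster variety to each phase, and deduces the support property from a Crofton formula.
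\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The $\mathfrak{sl}_2$-cluster algebra of a marked surface has a geometric description at three levels. Its elements are combinations of curves in a skein algebra. Its real tropical points are measured laminations. Finally, rotating a quadratic differential produces a circle of laminations, and Bridgeland--Smith \cite{BS} proved that this circle comes from a stability condition on the associated $3$-Calabi--Yau category.

Let $B_m$ denote the space of polynomials $P=z^m+a_2z^{m-2}+\dots+a_m$ with simple zeros, where $m\ge2$, and let $\widetilde B_m$ be its universal cover. For polygons the last result reads as follows.

\begin{introthm}[\cite{BS,Ik,BQS}]\label{intro:BS}
The space $\widetilde B_m$ is isomorphic to a connected component of the space of stability conditions on the $3$-Calabi--Yau category of the quiver $A_{m-1}$. The central charge is given by the periods of $y\,dz$ on the curve $y^2=P(z)$.
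\end{introthm}

For $\mathfrak{sl}_3$, the first level was developed by Ishibashi--Yuasa \cite{IY}, who realized the quantum cluster algebra by means of webs. Webs also describe the integral tropical points \cite{IK}. The third level is predicted by the theory of spectral networks \cite{GMN} and by Kontsevich--Soibelman \cite{KS14}: periods of spectral curves of higher rank should be central charges of stability conditions.

The obstacle is the one met in \cite{IY}, namely that the quivers are usually of infinite mutation type. The proof of Theorem~\ref{intro:BS} uses the fact that a generic phase of a quadratic differential determines a triangulation, hence a seed, hence a heart of finite length. In higher rank the phases of stable objects are expected to be dense in whole intervals \cite{Wild}. A generic phase then determines no seed, and the support property no longer comes for free. In this paper we overcome this obstacle for polynomial differentials of top degree, in all simply-laced types.

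\subsection{Comparison of differentials and stability conditions}

Let $\Delta\neq A_1$ be a simply-laced Dynkin diagram with Coxeter number $h$, and let $I=I_+\sqcup I_-$ be the bipartition of its vertices. For a sign $b$, put $a:=-b$ and let $Q_b$ be the quiver with vertices $(i,j)$, where $i\in I$ and $1\le j\le m-1$, and arrows
\begin{equation}\label{eq:quiver}
\begin{aligned}
&(i,j+1)\to(i,j) &&\text{for } i\in I,\\
&(k,j)\to(i,j),\quad (i,j)\to(k,j+1) &&\text{for adjacent } k\in I_b,\ i\in I_a .
\end{aligned}
\end{equation}
This is the triangle product $\Delta\boxtimes A_{m-1}$. Fix a non-degenerate potential on $Q_+$ \cite{DWZ}, and let $\cD$ be the finite-dimensional derived category of its complete Ginzburg algebra. We write $\Stab(\cD)$ for the manifold of stability conditions with the support property, and $\pi\colon\Stab(\cD)\to\Hom(K(\cD),\bC)$ for the central charge map.

To $P\in B_m$ we associate in Section~\ref{sec:lattice} a lattice $H_P$ with an intersection form and a period map $Z_P\colon H_P\to\bC$. For $\Delta=A_{h-1}$ they are
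\[
H_P=H_1(\{y^h=P(z)\},\bZ),\qquad Z_P(\gamma)=\mathrm{const}\cdot\oint_\gamma y\,dz .
\]
A Coxeter element $c$ acts on $H_P$; in type $A$ it is a deck transformation. The map $Z_P$ lies in the $(m-1)$-dimensional space
\[
E:=\{f\in\Hom(H_P,\bC)\mid f\circ c=e^{-2\pi\ii/h}f\}.
\]
Over $\widetilde B_m$ we identify all the lattices $H_P$ with a single lattice $H$.

\begin{introthm}[Differentials as stability conditions: Section~\ref{sec:comparison}]\label{intro:main}
There exist an isomorphism $K(\cD)\cong H$, taking the Euler form to the intersection form, and a holomorphic map
\[
\sigma\colon\widetilde B_m\longrightarrow\Stab(\cD)
\]
such that the central charge of $\sigma(P)$ is $Z_P$. Moreover, $\sigma$ is a covering map onto a connected component of $\pi^{-1}(E)$.
\end{introthm}

For $\Delta=A_2$ the quiver is the mutable part of a seed of $\mathrm{Gr}(3,m+3)$, which is of infinite mutation type for $m\geq7$. If $m+3=3r$, it is mutation-equivalent to the unfrozen part of the quiver of \cite{IY} for the $2r$-gon, by \cite{Fr}. Thus Theorem~\ref{intro:main} supplies the third level for these web algebras, with cubic differentials in place of quadratic ones.

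Since $\pi$ is a local homeomorphism, the periods of spectral curves close to $y^h=P(z)$ are central charges as well. The strategy of the proof is the following.
\begin{description}
\item[Step 1] The differential makes $\bC$ a flat surface of non-positive curvature. Given a phase $\phi$, the geodesics from a point $\xi$ at infinity to the zeros define a basis of $H_P$ indexed by the vertices of $Q_\pm$.
\item[Step 2] When $\xi$ moves, the basis changes by mutations. Hence the coordinates of $\theta_\phi:=\mathrm{Im}(e^{-\pi\ii\phi}Z_P)$ transform as those of a tropical point. We obtain a heart by tilting a module category at $\theta_\phi$. This point need not lie in the cluster complex.
\item[Step 3] A $\theta_\phi$-semistable object is a module for \emph{every} choice of $\xi$. Its dimension vectors are its intersection numbers with straight lines, so these numbers are non-negative. A Crofton formula then bounds its class by its mass.
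\item[Step 4] The hearts for varying $\phi$ are glued into a slicing, and the bound of Step~3 lets us continue it over all of $\widetilde B_m$.
\end{description}

\subsection{Semistable objects}

The construction also gives information on semistable objects. The terms below are defined in Sections~\ref{sec:flat} and~\ref{sec:realization}. For each $P$, all but finitely many phases modulo $\bZ$ are regular.

\begin{introthm}[Semistable objects: Section~\ref{sec:comparison}]\label{intro:objects}
Let $P\in\widetilde B_m$.
\begin{enumerate}
\item For every saddle connection $\kappa$ and every root $\alpha$, there is a $\sigma(P)$-semistable object of class $\alpha\otimes\kappa$.
\item Let $\phi$ be a regular phase and $\xi$ a regular point at infinity. The $\sigma(P)$-semistable objects of phase $\phi$ are the $\theta_\phi$-semistable objects, in the sense of King, of a finite length heart with quiver $Q_\pm$ marked by $(P,\phi,\xi)$. Their classes meet every regular line non-negatively.
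\end{enumerate}
\end{introthm}

We do not treat other marked surfaces, or spectral curves far from the cyclic ones. We also do not determine the deck group of $\sigma$, or compare Donaldson--Thomas invariants with counts of finite webs in spectral networks.

\subsection{Related works}

The quivers $\Delta\boxtimes A_{m-1}$ were proposed as BPS quivers of these curves by Cecotti--Neitzke--Vafa \cite{CNV}. Spectral networks of polynomial cubic differentials were studied by Neitzke \cite{Ne}. Smith \cite{Sm} related the higher-rank quivers of surfaces to Fukaya categories of threefolds and discussed the expected stability conditions. Haiden--Katzarkov--Simpson \cite{HKS} formulated a conjecture of the same kind for Fukaya categories with coefficients, and proved it for certain discs with at most six marked points and coefficients of type $A_2$. We are not aware of an earlier construction over the whole of $\widetilde B_m$ for quivers of infinite mutation type.

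Several ingredients come from elsewhere. Non-elliptic webs are dual to triangulated CAT(0) discs by Fontaine--Kamnitzer--Kuperberg \cite{FKK}, and Early--Lam \cite{EL} relate such discs to the positive tropical Grassmannian. Our flat surfaces are continuous versions of these discs. Their relation to affine buildings is studied in \cite{KNPS,Pa,LTW}. The bases in Step~1 imitate the retraction of a building from a chamber at infinity, as in \cite{GL}. Their transformation rule is a Pitman transform \cite{BBO}, and the mutation sequence is a standard one for Bott--Samelson quivers \cite{SW}. The numerical torsion pairs are those of \cite{BKT}; for their use in cluster theory see \cite{Na,Br17}.

\subsection*{Organization of the paper}
Section~\ref{sec:flat} contains the flat geometry, and Section~\ref{sec:hearts} the categorical preliminaries. In Section~\ref{sec:realization} we match the two and prove the bound of Step~3. Theorems~\ref{intro:main} and~\ref{intro:objects} are proved in Section~\ref{sec:comparison}.

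\subsection*{Notation on root systems}
Let $R$ be the root lattice with its Cartan form $(\ ,\ )$, and put $\zeta:=e^{2\pi\ii/h}$. Let $c_\pm$ be the product of the simple reflections in $I_\pm$, and $c:=c_+c_-$. We use the standard properties of the Coxeter plane \cite[Section 3.17]{Hu}. We identify this plane isometrically with $\bC$ so that $c$ acts as $\zeta$, and write $p\colon R\otimes\bR\to\bC$ for the orthogonal projection.

The root hyperplanes cut $\bC$ along $2h$ rays, called \emph{walls}, into sectors of angle $\pi/h$. A vector $u$ off the walls is \emph{regular}. It lies in an open Weyl chamber, whose simple roots we denote by $\alpha_i(u)$, $i\in I$. The roots orthogonal to a wall of the sector of $u$ are the $\pm\alpha_i(u)$ with $i\in I_a$, for a sign $a$ called the \emph{type} of the wall. Types alternate. If $u'$ lies in the next sector, across a wall of type $a$, then
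\begin{equation}\label{eq:reflection}
\alpha_i(u')=-\alpha_i(u)\quad(i\in I_a),\qquad
\alpha_k(u')=\alpha_k(u)+\sum_{i\sim k}\alpha_i(u)\quad(k\in I_{-a}).
\end{equation}
The \emph{parity} of $u$ is the type of the first wall met on turning $u$ clockwise. All these notions are equivariant under $c$.

\section{Flat geometry of polynomial differentials}\label{sec:flat}

\subsection{The charge lattice}\label{sec:lattice}
For $P\in B_m$, let $Y$ be the plane with the metric $|P|^{1/h}|dz|$. Away from the zeros it has flat charts $w$ with $dw^h=P\,dz^h$, whose transitions are $w\mapsto\zeta^jw+\mathrm{const}$. Each zero has cone angle $2\pi+2\pi/h$. Hence $Y$ is a complete CAT(0) space \cite{BH}.

A \emph{saddle connection} is a straight segment between two zeros with no zero in its interior. Geodesics are unique, so there are finitely many saddle connections. A \emph{line} is an oriented bi-infinite straight path avoiding the zeros.

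A neighborhood of infinity is covered by flat half-planes. The ideal boundary $\partial Y$ is the circle of asymptotic directions of rays, and we identify these circles for all $P$ by $\arg z$. Rays with the same ideal point are eventually parallel in a flat sector. For $\xi\in\partial Y$ and $y\in Y$ there is a unique geodesic from $\xi$ to $y$, which depends continuously on $(P,\xi,y)$. We always orient it away from $\xi$, and write $u_\xi$ for its direction near $\xi$.

Let $\mathcal R$ be the local system on the complement of the zeros which is $R$ in each chart, with transition $c^j$ over $w\mapsto\zeta^jw+\mathrm{const}$. Remove small discs around the zeros, and let $H_P$ be the first homology with coefficients in $\mathcal R$ relative to their boundary circles. For any finite tree in $Y$ having all the zeros among its vertices, $H_P$ is the group of chains $\sum\alpha_\kappa\otimes\kappa$ on its edges whose boundary vanishes at the other vertices. Put
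\[
Z_P(\alpha\otimes\kappa):=\int_\kappa\overline{p(\alpha)}\,dw .
\]
Since $1-c$ is invertible over $\mathbb Q$, the ends of a cycle can be closed up by small circles around the zeros. The Cartan form then gives the intersection form $\langle\ ,\ \rangle$ on $H_P$. In type $A_{h-1}$ we have $R\subset\bZ^h$, and $c$ permutes the $h$ sheets of $y^h=P(z)$ cyclically. This gives the description in the introduction. The eigenvalue $\zeta^{-1}$ of $c$ on $R\otimes\bC$ is simple, so $\dim E=m-1$.

For a line $L$, trivialize $\mathcal R$ along $L$ by a chart. Let $n_L\colon H_P\to R$ be the sum of the coefficients of a cycle at its crossings with $L$, counted positively from left to right.

\begin{lem}\label{lem:period}
The map $\widetilde B_m\to E$, $P\mapsto Z_P$, is a local biholomorphism.
\end{lem}
\begin{proof}
The dimensions agree. Let $\dot P$, of degree at most $m-2$, be in the kernel of the differential. Then the form $\dot Py^{1-h}dz$ on $y^h=P$ has a primitive vanishing at all the zeros. This primitive is $f(z)y$ for a polynomial $f$. Hence $\dot P=f'P+fP'/h$, which has degree at least $m-1$ unless $f=0$.
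\end{proof}

Fix a phase $\phi\in\bR$ and write
\[
e^{-\pi\ii\phi}Z_P=\mu_\phi+\ii\theta_\phi ,\qquad w_\phi:=-\ii e^{-\pi\ii\phi}w .
\]
We identify tangent planes with the Coxeter plane by $dw_\phi$. For a straight segment $\kappa$ with displacement $x$ in the chart $w_\phi$,
\begin{equation}\label{eq:thetamu}
\theta_\phi(\alpha\otimes\kappa)=(\alpha,x),\qquad \mu_\phi(\alpha\otimes\kappa)=(\alpha,\ii x).
\end{equation}
A segment, a line or an ideal point is \emph{regular} if its direction is regular, and \emph{singular} otherwise. A regular oriented segment $\kappa$ carries the sections $\alpha_i(\kappa)$ of $\mathcal R$. The finitely many singular ideal points cut $\partial Y$ into \emph{chambers}.

The phase $\phi$ is \emph{regular} for $P$ if every saddle connection is regular. This is an open condition on $(P,\phi)$. We call $P$ \emph{generic} if for each $\phi$ at most one saddle connection is singular.

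\begin{lem}\label{lem:generic}
Generic polynomials are dense in $B_m$.
\end{lem}
\begin{proof}
Let $\kappa\neq\kappa'$ be saddle connections, and take an interior point $y$ of $\kappa$ not on $\kappa'$. The distance to $\kappa'$ is convex. So any geodesic through $y$ orthogonal to the shortest path from $y$ to $\kappa'$ misses $\kappa'$. After a small perturbation we get a line $L$ which crosses $\kappa$ and misses $\kappa'$.

The functional $\overline{p\circ n_L}$ belongs to $E$. For a root $\alpha$, it kills $\alpha\otimes\kappa'$ but not $\alpha\otimes\kappa$. By Lemma~\ref{lem:period}, the ratio of the periods of $\kappa$ and $\kappa'$ is non-constant on $\widetilde B_m$. Thus the non-generic polynomials lie in countably many proper real analytic subsets.
\end{proof}

\subsection{The basis attached to a point at infinity}
Call $(\phi,\xi)$ \emph{admissible} for $P$ if all straight pieces of the geodesics from $\xi$ to the zeros are regular. This holds whenever $\phi$ and $\xi$ are regular. These geodesics form a planar forest, whose trees are ordered from left to right as seen from $\xi$.

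At a zero $z$, the directions in which the geodesic from $\xi$ can be continued form a closed interval of length $2\pi/h$ with regular ends. It contains exactly two walls, one of each type. We call them the \emph{slots} of $z$, and draw them as short extra edges of the forest. They are distinct from all the other edges, which are regular. The planar structure orders the $2m$ slots from left to right.

Truncate the forest in a flat sector around $\xi$, and join the cut ends to a point $o$ of the sector. For a zero $z$ and $i\in I$, put
\[
\eta_i(z):=\sum_\kappa\alpha_i(\kappa)\otimes\kappa ,
\]
where $\kappa$ runs over the straight pieces of the path from $o$ to $z$. On the piece leaving $o$ we use the coefficient $\alpha_i(u_\xi)$.

\begin{dfn}
For $i\in I_\epsilon$ and $1\le j\le m$, let $\eta_{i,j}:=\eta_i(z)$, where $z$ is the zero carrying the $j$-th slot of type $\epsilon$. Put
\[
\gamma_{i,j}:=\eta_{i,j+1}-\eta_{i,j}\in H_P\qquad(1\le j\le m-1).
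\]
\end{dfn}

\begin{lem}\label{lem:basis}
Let $(\phi,\xi)$ be admissible, let $b$ be the parity of $u_\xi$, and put $a=-b$.
\begin{enumerate}
\item In each tree of the forest, the types of the slots read $b,a,b,a,\dots,b,a$.
\item The $\gamma_{i,j}$ form a $\bZ$-basis of $H_P$. It is locally constant on the set of admissible triples $(P,\phi,\xi)$, and this set is open.
\item Let $L$ be a line starting at $\xi$, with $j$ zeros on its left. Then
\[
n_L\Big(\sum_{i,l}d_{i,l}\gamma_{i,l}\Big)=\sum_{i\in I}d_{i,j}\,\alpha_i(L),\qquad\text{where }d_{i,0}=d_{i,m}=0 .
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose that the edge entering $z$ has parity $b$. The left slot of $z$ has type $b$ and the right one has type $a$. The edges leaving $z$ to the left of, between, and to the right of the slots have parities $b$, $a$ and $b$, respectively. By induction from the leaves, the subtree at $z$ reads $(ba)^r\,b\,(ab)^s\,a\,(ba)^t$, which is a power of $ba$.

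(2) The $\alpha_i(\kappa)$ form a basis of $R$ on the edge $\kappa$ entering $z$. By triangularity, the $\eta_i(z)$ form a basis of the group of all chains on the tree rooted at $o$. The boundary of $\eta_i(z)$ at $o$ is $-\alpha_i(u_\xi)$. This proves the first claim.

Under a small deformation the geodesics move continuously, and their directions stay in the same sectors. So the chains $\eta_i(z)$ and the slots move continuously. No slot lies on the geodesic leading to another one, so their order is preserved.

(3) The line $L$ passes between two consecutive trees, or on one side of all of them. Place $o$ on its left. Then $n_L(\eta_i(z))$ is $\alpha_i(L)$ if $z$ is on the right of $L$, and zero otherwise. The zeros on the left carry the first $j$ slots of each type.
\end{proof}

\subsection{Change of chamber}
Let $\phi$ be regular. Let $v\in\partial Y$ be singular of type $a$, and put $b=-a$. Take $\xi,\xi'$ in the two chambers next to $v$, with $u_\xi$ turned clockwise from $u_v$. Then $u_\xi$ has parity $b$ and $u_{\xi'}$ has parity $a$. Denote the two bases by $\gamma_{i,j}$ and $\gamma'_{i,j}$.

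For $e\in H_P$ with $\theta_\phi(e)\neq0$, put $(e^+,e^-):=(e,0)$ if $\theta_\phi(e)>0$, and $(e^+,e^-):=(0,e)$ otherwise.

\begin{prop}\label{prop:pitman}
There are classes $e_{i,j}$, for $i\in I_a$ and $1\le j\le m-1$, with $\theta_\phi(e_{i,j})\neq0$ and
\begin{align}
e_{i,m-1}&=\gamma_{i,m-1}, & e_{i,j}&=\gamma_{i,j}+e_{i,j+1}^-\quad(j<m-1),\label{eq:e}\\
\gamma'_{i,j}&=-e_{i,j}+e_{i,j-1}^-, & \gamma'_{k,j}&=\gamma_{k,j}+\sum_{i\sim k}e_{i,j}^+\quad(k\in I_b),\label{eq:gamma}
\end{align}
where $e^-_{i,0}:=0$. For each $j$, one of the following holds for all $i\in I_a$ at once.
\begin{enumerate}
\item[(i)] $e_{i,j}=\alpha_i(u_\xi)\otimes\kappa$, for a saddle connection $\kappa$ which crosses a flat strip of direction $u_v$ coming from $v$.
\item[(ii)] $e_{i,j}=-\sum_\kappa\alpha_i(\kappa)\otimes\kappa$, where $\kappa$ runs over the pieces of a geodesic between two distinct zeros.
\end{enumerate}
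\end{prop}
\begin{proof}
Let $z_1,\dots,z_r$ be the zeros joined to $v$ by straight rays, from left to right. The geodesic from $v$ to any other zero consists of one of these rays followed by regular saddle connections.

The interval of continuations at $z_l$ is bounded by two walls of type $a$, and its midpoint is a wall of type $b$. The saddle connections which continue the ray lie in the interior of this interval. Hence, for $\xi$ and $\xi'$ close to $v$, the two forests are obtained from that of $v$ by tilting the rays. The slots agree, except for the slot of type $a$ at each $z_l$. For $\xi$ it is the right end of the interval, and so the last slot of the tree of $z_l$. For $\xi'$ it is the left end, and so the first slot.

By Lemma~\ref{lem:basis}(1), the $j$-th slots of the two types lie in the same tree, say that of $z_l$. For $i\in I_a$ put
\[
M_{i,j}:=\eta_i(z_l),\qquad e_{i,j}:=M_{i,j+1}-\eta_{i,j}.
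\]

Suppose first that the $j$-th slot of type $a$ is last in its tree. Then $e_{i,j}=\eta_i(z_{l+1})-\eta_i(z_l)$. The strip between the rays to $z_l$ and $z_{l+1}$ extends indefinitely without meeting a zero, since the first zero met would be among $z_1,\dots,z_r$. This is case (i). The root $\alpha_i(u_\xi)$ is orthogonal to $u_v$ and positive on its right, so $\theta_\phi(e_{i,j})>0$.

Otherwise $M_{i,j+1}=M_{i,j}$, and the slot belongs to a zero $z\ne z_l$ of the tree. This is case (ii), for the geodesic from $z_l$ to $z$, and $\theta_\phi(e_{i,j})<0$. In both cases
\begin{equation}\label{eq:M}
e_{i,j}^+=M_{i,j+1}-M_{i,j},\qquad e_{i,j}^-=M_{i,j}-\eta_{i,j}.
\end{equation}
Together with $M_{i,m}=\eta_{i,m}$, this gives \eqref{eq:e}.

On passing from $\xi$ to $\xi'$, the coefficients change only on the rays, and there by \eqref{eq:reflection}. So for $z$ in the tree of $z_l$ we have
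\[
\eta'_i(z)=\eta_i(z)-2\eta_i(z_l),\qquad \eta'_k(z)=\eta_k(z)+\sum_{i\sim k}\eta_i(z_l).
\]
The slot of type $a$ at $z_l$ moves from the last place of its tree to the first. Therefore
\[
\eta'_{i,1}=-M_{i,1},\qquad \eta'_{i,j+1}=\eta_{i,j}-M_{i,j}-M_{i,j+1},\qquad \eta'_{k,j}=\eta_{k,j}+\sum_{i\sim k}M_{i,j}.
\]
Taking differences and using \eqref{eq:M}, we get \eqref{eq:gamma}.
\end{proof}

\subsection{A Crofton formula}
Say that $\gamma\in H_P$ \emph{meets a regular line $L$ non-negatively} if $n_L(\gamma)\in\sum_i\bR_{\ge0}\,\alpha_i(L)$. Fix a norm on $H\otimes\bR$.

\begin{prop}\label{prop:crofton}
Every point of $\widetilde B_m$ has a neighborhood $U$ and a constant $C>0$ with the following property. Let $P\in U$ and $\phi\in\bR$. If $\gamma$ meets every line regular for $\phi$ non-negatively, then $\|\gamma\|\le C\mu_\phi(\gamma)$.
\end{prop}
\begin{proof}
On the cyclic cover $\widehat Y=\{y^h=P\}$ the form $dw_\phi$ is single-valued and $\mathcal R$ is trivial. The full preimage of $\gamma$ is a class $\widehat\gamma\in H_1(\widehat Y,\text{zeros})\otimes R$, and the map $\gamma\mapsto\widehat\gamma$ is injective.

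Let $u$ be a regular unit vector which is not the direction of a saddle connection of $\widehat Y$. Trajectories of direction $u$ project to geodesics of $Y$, so they end at zeros or leave every compact set. Hence the trajectories through the zeros cut $\widehat Y$ into finitely many half-planes and strips, with one zero on each boundary line. Each strip $s$, of width $\ell_s$, is crossed from left to right by one saddle connection $\kappa_s$. The surface retracts onto the union of the $\kappa_s$. The core of $s$ projects to a regular line $L_s$, and
\[
\widehat\gamma=\sum_s\kappa_s\otimes n_{L_s}(\gamma).
\]

Pair the coefficients of $\widehat\gamma$ with $u$ and integrate the transverse form $(\ii dw_\phi,u)$. Since $h\geq3$, we have
\[
\sum_{j=0}^{h-1}(\alpha,\zeta^ju)\,(\ii x,\zeta^ju)=\frac h2\,(\alpha,\ii x)
\]
for $\alpha\in R$ and $x\in\bC$. By \eqref{eq:thetamu} we obtain
\begin{equation}\label{eq:crofton}
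\frac h2\,\mu_\phi(\gamma)=\sum_s\ell_s\,\big(n_{L_s}(\gamma),u\big).
\end{equation}
If $u$ makes an angle at least $\pi/4h$ with all the walls, the hypothesis gives $(n_{L_s}(\gamma),u)\geq\delta\,|n_{L_s}(\gamma)|$, with $\delta>0$ depending only on $\Delta$. Moreover $\sum_s|n_{L_s}(\gamma)|$ is a norm in $\gamma$.

Finally, choose finitely many directions in the chart $w$, none of them the direction of a saddle connection at the given point, so that for every $\phi$ one of them satisfies the angle condition. Their strip decompositions persist on a neighborhood $U$, with widths bounded below.
\end{proof}

\section{Hearts and numerical torsion pairs}\label{sec:hearts}

\subsection{Simple tilts}
We draw $\dim\Ext^1(S',S)$ arrows from a simple object $S$ to a simple object $S'$. The Euler form $\chi(S,S')$ is then the number of arrows $S\to S'$ minus the number of arrows $S'\to S$. The standard heart of $\cD$ has quiver $Q_+$.

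A \emph{cluster heart} is one obtained from the standard heart by finitely many tilts at simple objects. By Keller--Yang \cite{KY}, every cluster heart has finite length, and both tilts at a simple object $S$ mutate the quiver at $S$. The class $[S]$ is replaced by $-[S]$, and the other simple classes change as follows.
\begin{itemize}
\item For the tilt which replaces $S$ by $S[1]$, add $[S]$ to $[S']$ once for each arrow $S\to S'$.
\item For the tilt which replaces $S$ by $S[-1]$, add $[S]$ to $[S']$ once for each arrow $S'\to S$.
\end{itemize}
The first basis is the image of the second under the transvection $x\mapsto x+\chi(S,x)[S]$.

Let $\cA$ be a cluster heart and $\theta\colon K(\cD)\to\bR$ a homomorphism. Let $\cT_\theta$ (resp.\ $\overline\cT_\theta$) consist of the objects of $\cA$ all of whose non-zero quotients have $\theta>0$ (resp.\ $\theta\ge0$). Let $\cF_\theta$ (resp.\ $\overline\cF_\theta$) consist of those all of whose non-zero subobjects have $\theta<0$ (resp.\ $\theta\le0$). Then $(\cT_\theta,\overline\cF_\theta)$ and $(\overline\cT_\theta,\cF_\theta)$ are torsion pairs \cite{BKT}, and $\cW_\theta:=\overline\cT_\theta\cap\overline\cF_\theta$ is the category of $\theta$-semistable objects \cite{Ki}.

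The definitions give the following \emph{sign criterion}. A torsion pair with $\theta>0$ on its non-zero torsion objects and $\theta\le0$ on its torsion-free objects is $(\cT_\theta,\overline\cF_\theta)$. The pair $(\overline\cT_\theta,\cF_\theta)$ is characterized in the same way.

Let $\cU_\theta\subset\overline\cU_\theta$ be the aisles generated by $\cA[n]$, $n\ge1$, together with $\cT_\theta$ or $\overline\cT_\theta$. Then $\cW_\theta=\overline\cU_\theta\cap\cU_\theta^\perp$. On the heart $\cH_\theta=\langle\overline\cF_\theta[1],\cT_\theta\rangle$ of $\cU_\theta$ we have $\theta\ge0$. If $\cW_\theta=0$, then $\theta>0$ on its non-zero objects.

For a simple object $S$ with $\theta(S)\neq0$, the \emph{$\theta$-tilt} at $S$ is the one which replaces $S$ by $S[1]$ if $\theta(S)<0$, and by $S[-1]$ if $\theta(S)>0$. Its inverse is again a $\theta$-tilt.

\begin{lem}\label{lem:tilt}
A $\theta$-tilt does not change the subcategories $\cU_\theta$, $\overline\cU_\theta$ and $\cW_\theta$ of $\cD$.
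\end{lem}
\begin{proof}
We may assume that $\theta(S)<0$. The new heart is $\cA'=\langle S[1],{}^\perp S\rangle$, where ${}^\perp S\subset\cA$. Since $\overline\cT_\theta\subset{}^\perp S$, the aisle $\cU_\theta$ lies between the aisles of $\cA'[1]$ and $\cA'$. It therefore comes from a torsion pair in $\cA'$.

The torsion objects are extensions of objects of $\cT_\theta$ by copies of $S[1]$, and the torsion-free objects lie in $\overline\cF_\theta$. So the sign criterion applies. The same argument works for $\overline\cU_\theta$.
\end{proof}

\subsection{Rotating the phase}
Let $Z\colon K(\cD)\to\bC$ be a homomorphism, and write $e^{-\pi\ii\phi}Z=\mu_\phi+\ii\theta_\phi$ as before. We abbreviate the subscript $\theta_\phi$ to $\phi$.

\begin{lem}\label{lem:local}
Let $\cA$ be a cluster heart and $J$ an interval. Suppose that $\mu_\phi>0$ on the non-zero objects of $\cW_\phi$ for all $\phi\in J$. Then the following hold for $\phi<\psi$ in $J$.
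\begin{enumerate}
\item $\overline\cT_\psi\subset\cT_\phi$. In particular $\cU_\phi[1]\subset\cU_\psi\subset\cU_\phi$.
\item Each object of $\cU_\phi\cap\cU_\psi^\perp=\cT_\phi\cap\overline\cF_\psi$ has a finite filtration with factors in categories $\cW_\tau$, where $\tau\in(\phi,\psi]$ strictly decreases from subobjects to quotients.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The quotients of $N\in\cA$ have finitely many classes. So the condition $N\in\overline\cT_\tau$ is closed in $\tau$, and the condition $N\in\cT_\tau$ is open.

Let $N\in\overline\cT_\tau$. A non-zero quotient with $\theta_\tau=0$ is semistable, so it has $d\theta_\tau/d\tau=-\pi\mu_\tau<0$. Thus $N\in\cT_{\tau'}$ for all $\tau'$ slightly less than $\tau$. Together with closedness, this proves (1).

(2) Let $N\neq0$, and let $\tau\in[\phi,\psi]$ be maximal with $N\in\overline\cT_\tau$. Then $\tau>\phi$ and $N\notin\cT_\tau$. Let $N'\subset N$ be the torsion part for $\cT_\tau$. The quotient $N/N'$ is a non-zero object of $\cW_\tau$, and $N'\in\cT_\tau\cap\overline\cF_\psi$. We conclude by induction on the length.
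\end{proof}

A stability condition $(Z,\cP)$ has the \emph{support property with constant $C$} if $\|[X]\|\le C|Z(X)|$ for all semistable $X$. We use Bridgeland's deformation theorem in the following form \cite[Theorems 1.2 and 7.1]{Br07}, \cite[Appendix A]{BMS}. The space $\Stab(\cD)$ is Hausdorff and $\pi$ is a local homeomorphism. The constant $C$ can be chosen locally uniformly. If $0<\epsilon<1/8$ and $\|Z'-Z\|<\sin(\pi\epsilon)/C$, then there is $(Z',\cP')\in\Stab(\cD)$ such that $\cP'$ is at distance less than $\epsilon$ from $\cP$.

\begin{dfn}
A stability condition $(Z,\cP)$ is \emph{adapted} to $(\cA,\phi)$ if $\cA\subset\cP(\phi-1,\phi+1)$.
\end{dfn}

This is an open condition, since $\cA$ has finitely many simple objects.

\begin{lem}\label{lem:adapted}
If $(Z,\cP)$ is adapted to $(\cA,\phi)$, then $\cP(>\phi)=\cU_\phi$ and $\cP(\phi)=\cW_\phi$. In particular, it is determined by $Z$, $\cA$ and $\phi$.
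\end{lem}
\begin{proof}
The aisles $\cP(>\phi)$ and $\cP(\geq\phi)$ lie between those of $\cA[1]$ and $\cA$. Apply the sign criterion to the corresponding torsion pairs. A stability condition is determined by its central charge and one heart.
\end{proof}

\section{Realization of the charge lattice inside the category}\label{sec:realization}

\subsection{Marked hearts}
\begin{dfn}
Let $(\phi,\xi)$ be admissible for $P$, and let $b$ be the parity of $u_\xi$. A heart \emph{marked by} $(P,\phi,\xi)$ is a cluster heart with a labeling $S_{i,j}$ of its simple objects which identifies its quiver with $Q_b$. Its \emph{marking} is the isomorphism $K(\cD)\cong H_P$ given by $[S_{i,j}]\mapsto\gamma_{i,j}$.
\end{dfn}

Through the marking we regard $Z_P$, $\theta_\phi$, $\mu_\phi$ and $n_L$ as maps on $K(\cD)$.

\begin{lem}\label{lem:base}
There is a triple $(P,\phi,\xi)$, with $\phi$ and $\xi$ regular, which marks the standard heart so that $\chi$ corresponds to the intersection form.
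\end{lem}
\begin{proof}
Take $m$ points on a horizontal line in the Euclidean plane. Slit the plane vertically upwards from each of them, and insert a wedge of angle $2\pi/h$. The resulting surface is conformally $\bC$, and $dw^h$ is a polynomial differential with $m$ simple zeros. Its saddle connections are the consecutive segments $\kappa_1,\dots,\kappa_{m-1}$.

Take a regular $\phi$, and a regular $\xi$ at infinity in the lower half-plane such that $u_\xi$ has parity $b=+$. In the chart of that half-plane, $\gamma_{i,j}=\alpha_i\otimes\kappa_j$ with $\alpha_i=\alpha_i(u_\xi)$.

Put $s(\alpha,\beta):=((1-c)^{-1}\alpha,\beta)$, so that $s(\alpha,\beta)+s(\beta,\alpha)=(\alpha,\beta)$. The counterclockwise monodromy of $\mathcal R$ around a zero is $c^{-1}$. So an incoming end with coefficient $\alpha$ is closed up by a counterclockwise circle with initial coefficient $(1-c^{-1})^{-1}\alpha$. Counting the crossings of these circles gives
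\[
\langle\alpha\otimes\kappa_j,\beta\otimes\kappa_j\rangle=s(\beta,\alpha)-s(\alpha,\beta),\qquad
\langle\alpha\otimes\kappa_j,\beta\otimes\kappa_{j+1}\rangle=-s(\beta,\alpha).
\]

In terms of the simple reflections of $u_\xi$ we have $c=c_ac_b$. For the fundamental weights this gives $(1-c)\varpi_i=\alpha_i$ if $i\in I_a$, and $(1-c)\varpi_k=\alpha_k+\sum_{i\sim k}\alpha_i$ if $k\in I_b$. Hence $s(\alpha_i,\alpha_i)=1$ for all $i$, and $s(\alpha_k,\alpha_i)=-1$ for adjacent $k\in I_b$ and $i\in I_a$. All other values on simple roots are zero. This agrees with \eqref{eq:quiver}.
\end{proof}

\begin{prop}\label{prop:transport}
Let $\phi$, $\xi$ and $\xi'$ be regular, and let $\cA$ be marked by $(P,\phi,\xi)$. Then a sequence of $\theta_\phi$-tilts takes $\cA$ to a heart marked by $(P,\phi,\xi')$ with the same marking. The sequence of vertices depends only on the types of the singular ideal points crossed from $\xi$ to $\xi'$ and on the direction of crossing.
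\end{prop}
\begin{proof}
By Lemma~\ref{lem:basis}(2), and since $\theta_\phi$-tilts can be inverted, it suffices to treat the situation of Proposition~\ref{prop:pitman}. For $j=m-1,m-2,\dots,1$ in turn, tilt at all the vertices $(i,j)$ with $i\in I_a$.

By descending induction on $j$, when the turn of $(i,j)$ comes, the arrows at this vertex are
\[
(k,j)\to(i,j)\quad(k\sim i),\qquad (i,j)\to(i,j-1),\qquad (i,j)\to(i,j+1),
\]
omitting those with an index out of range. Indeed, the mutation at $(i,j)$ reverses these arrows, removes the arrows $(i,j-1)\to(k,j)$, and creates the arrows $(k,j)\to(i,j+1)$. At the end the quiver is $Q_a$.

If the class at $(i,j)$ is $e$, the $\theta_\phi$-tilt replaces it by $-e$. It adds $e^+$ at each $(k,j)$ with $k\sim i$, and adds $e^-$ at $(i,j\pm1)$. By \eqref{eq:e} we have $e=e_{i,j}$, so all the tilts are defined. By \eqref{eq:gamma} the final classes are the $\gamma'_{i,j}$.
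\end{proof}

\subsection{Positivity of semistable objects}
Call $(\phi,\xi)$ \emph{good} for $P$ if $\xi$ is regular and one of the following holds:
\begin{itemize}
\item the phase $\phi$ is regular;
\item exactly one saddle connection $\kappa$ is singular, and some line starting at $\xi$ crosses $\kappa$.
\end{itemize}
In the second case no geodesic from $\xi$ runs along $\kappa$, by the uniqueness of geodesics. So good pairs are admissible. If $(\phi,\xi)$ is good, then so is $(\phi',\xi)$ for $\phi'$ near $\phi$, with the same basis. If $P$ is generic, every phase belongs to a good pair: in the singular case, take the starting point of a regular line crossing $\kappa$.

\begin{thm}\label{thm:positive}
Let $(\phi,\xi)$ be good for $P$, and let $\cA$ be a heart marked by $(P,\phi,\xi)$. Then the class of every $\theta_\phi$-semistable object $X\in\cA$ meets every regular line $L$ non-negatively.
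\end{thm}
\begin{proof}
Let $\xi'$ be the starting point of $L$, and let $j$ be the number of zeros on the left of $L$.

Suppose first that $\phi$ is regular. By Proposition~\ref{prop:transport} and Lemma~\ref{lem:tilt}, the object $X$ belongs to a heart marked by $(P,\phi,\xi')$ with the same marking. Its coordinates in the basis of $\xi'$ are Jordan--H\"older multiplicities, and we conclude by Lemma~\ref{lem:basis}(3).

Now let $\kappa$ be the singular saddle connection. We may assume that $X$ is stable. Let $\pm\beta_1,\dots,\pm\beta_r$ be the roots orthogonal to $\kappa$. Put $e_l:=\beta_l\otimes\kappa$, with signs chosen so that $\mu_\phi(e_l)>0$.

\smallskip\noindent
\textbf{The case $[X]\in\bR e_l$ for some $l$.}
Suppose that a regular line $L'$ of direction $u$ crosses $\kappa$. Write $e_l=\beta\otimes\kappa$ with $\kappa$ oriented from left to right, of displacement $x$. By \eqref{eq:thetamu}, $p(\beta)$ is a positive multiple of $\ii x$. Since $(\ii x,u)>0$, the root $n_{L'}(e_l)=\beta$ is positive with respect to $u$. Two geodesics cross at most once, so $e_l$ meets every regular line non-negatively.

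Now take for $L'$ a line from $\xi$ which crosses $\kappa$. By Lemma~\ref{lem:basis}(3), the class $[X]$ meets it non-negatively. So $[X]$ is a positive multiple of $e_l$, and we are done.

\smallskip\noindent
\textbf{The remaining case.}
Choose $\theta\colon K(\cD)\to\bR$ close to $\theta_\phi$, with $\theta(X)=0$ and $\theta(e_l)\neq0$ for all $l$. Then $X$ is $\theta$-stable. Let $\phi_-<\phi<\phi_+$ be close to $\phi$, so that $\theta_{\phi_-}(e_l)>0>\theta_{\phi_+}(e_l)$. The heart $\cA$ is marked by both triples $(P,\phi_\pm,\xi)$, with the same marking. Proposition~\ref{prop:transport} gives two sequences of tilts from $\xi$ to $\xi'$, at the same vertices. We call the one for $\phi_+$ the \emph{reference sequence}.

Call a step of the reference sequence \emph{critical} if $\theta_\phi$ vanishes on the class at which we tilt. Consider the description of these classes in Proposition~\ref{prop:pitman}. In case (ii) every summand $\alpha_i(\kappa')\otimes\kappa'$ has $\theta_\phi\geq0$. So in both cases a critical class is supported on the single saddle connection $\kappa$, and it is one of the $\pm e_l$.

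Moreover, all of $e_1,\dots,e_r$ then occur, up to sign, at the pairwise non-adjacent vertices $(i,j')$, $i\in I_a$, for one index $j'$. Thus $\chi(e_l,e_{l'})=0$ as soon as there is a critical step. In that case the transvections
\[
T_l(x):=x+\chi(e_l,x)\,e_l
\]
commute, fix all the $e_{l'}$, and preserve $\chi$ and $\theta_\phi$.

Perform $\theta$-tilts at the same sequence of vertices, and put $\Lambda:=\{l\mid\theta(e_l)>0\}$. We claim that at each stage the basis of simple classes is the image of the reference basis under $\prod_{l\in\Lambda}T_l^{k_l}$, where the integers $k_l$ depend on the stage but not on $\theta$.

At a non-critical step, $\theta$ is close to $\theta_\phi$, so it selects the same tilt as the reference sequence. The $k_l$ are then unchanged. At a critical step with class $\pm e_l$, it selects the opposite tilt exactly when $l\in\Lambda$. The two tilts differ by $T_l^{\pm1}$, and we change $k_l$ accordingly. This proves the claim.

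Let $\cA'$ be the final heart. By Lemma~\ref{lem:tilt} we have $X\in\cA'$. Let $d_{i,j'}(x)$ be the coordinates of a class $x$ in the basis of $\cA'$. Lemma~\ref{lem:basis}(3) for $\phi_+$ gives
\begin{equation}\label{eq:correction}
\sum_id_{i,j}(x)\,\alpha_i(L)=n_L(x)-\sum_{l\in\Lambda}k_l\,\chi(e_l,x)\,n_L(e_l).
\end{equation}

The derivation of \eqref{eq:correction} applies also to $\theta=\theta_{\phi_-}$, for which $\Lambda=\{1,\dots,r\}$. There the left-hand side equals $n_L(x)$, by Lemma~\ref{lem:basis}(3) for $\phi_-$. So the sum over all $l$ vanishes. The vectors $n_L(e_l)$ are all zero if $L$ misses $\kappa$, and they are linearly independent otherwise. Hence each term of the sum vanishes. Returning to our $\theta$, we get $n_L([X])=\sum_id_{i,j}([X])\,\alpha_i(L)$ with $d_{i,j}([X])\ge0$.
\end{proof}

Combining this with Proposition~\ref{prop:crofton}, we obtain the key estimate.

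\begin{cor}\label{cor:support}
In the situation of Theorem~\ref{thm:positive} we have $\|[X]\|\le C\mu_\phi(X)$. The constant $C$ is independent of $\phi$, $\xi$ and $\cA$, and locally uniform in $P$.
\end{cor}

\section{Comparison of differentials and stability conditions}\label{sec:comparison}

\subsection{Construction for a generic differential}

\begin{prop}\label{prop:generic}
Let $P$ be generic, let $\phi$ and $\xi$ be regular, and let $\cA$ be marked by $(P,\phi,\xi)$.
\begin{enumerate}
\item There is a stability condition $(Z_P,\cP)$ adapted to $(\cA,\phi)$. It has the support property with the constant of Corollary~\ref{cor:support}.
\item If $0<\epsilon<1/2$, and both the phase and $\xi$ stay regular throughout $[\phi-\epsilon,\phi+\epsilon]$, then $\cA\subset\cP(\phi-1+\epsilon,\phi+1-\epsilon]$.
\item For any regular $\phi'$ and $\xi'$, this stability condition is adapted to $(\cA',\phi')$ for some heart $\cA'$ marked by $(P,\phi',\xi')$ with the same marking.
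\end{enumerate}
\end{prop}
\begin{proof}
Choose $\phi_0\in(\phi-1,\phi)$ such that $Z_P(H_P)\cap\bR e^{\pi\ii\phi_0}=0$. This excludes only countably many values, and it makes $\phi_0$ regular.

By compactness, there are regular phases $\phi_0<\phi_1<\dots<\phi_N=\phi_0+1$ and points $\xi_l$ such that $(\tau,\xi_l)$ is good for all $\tau\in J_l:=[\phi_{l},\phi_{l+1}]$. The basis is then constant on $J_l$. We arrange that $\phi$ is interior to some $J_l$ with $\xi_l=\xi$.

Starting from $\cA$ on that interval, apply Proposition~\ref{prop:transport} at the phases $\phi_l$. This gives a marked heart $\cA_l$ on every $J_l$, all with the same marking. For $\tau\in J_l$, form $\cU_\tau$, $\cH_\tau$ and $\cW_\tau$ from $\cA_l$. By Lemma~\ref{lem:tilt}, the two definitions agree at each $\phi_l$. By Corollary~\ref{cor:support}, Lemma~\ref{lem:local} applies on every $J_l$.

Thus the aisles $\cU_\tau$ decrease, and $\Hom(\cW_\tau,\cW_{\tau'})=0$ for $\tau>\tau'$. Every object of
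\[
\mathcal G_l:=\cU_{\phi_0}\cap\cU_{\phi_l}^\perp
\]
has a finite filtration with factors in categories $\cW_\tau$, where $\tau\in(\phi_0,\phi_l]$ is decreasing. Non-zero objects of $\cW_\tau$ have central charge in $\bR_{>0}e^{\pi\ii\tau}$. We must show that $\mathcal G_N=\cH_{\phi_0}$.

We first prove $\cU_{\phi_0}[1]\subset\cU_{\phi_l}$ by induction on $l$. Suppose that it holds for some $l<N$. Then $\mathcal G_l$ is a torsion-free class in $\cH_{\phi_0}$ with tilt $\cH_{\phi_l}$. So $\mathcal G_l[1]$ is a torsion class in $\cH_{\phi_l}$. By Lemma~\ref{lem:local}(1), $\mathcal G':=\cU_{\phi_l}\cap\cU_{\phi_{l+1}}^\perp$ is a torsion-free class in $\cH_{\phi_l}$.

The image of a morphism from $\mathcal G_l[1]$ to $\mathcal G'$ lies in both classes. Non-zero objects of these classes have non-zero central charges, with phases in $(\phi_0+1,\phi_l+1]$ and $(\phi_l,\phi_{l+1}]$, respectively. These intervals are disjoint modulo $2$. Hence the morphism is zero, and $\mathcal G_l[1]\subset\cU_{\phi_{l+1}}$. Also $\cU_{\phi_l}[1]\subset\cU_{\phi_{l+1}}$. Since $\cU_{\phi_0}$ is generated by $\cU_{\phi_l}$ and $\mathcal G_l$, the induction step follows.

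Therefore $\mathcal G_N$ is a torsion-free class in $\cH_{\phi_0}$, with torsion class $\cH_{\phi_0}\cap\cH_{\phi_0+1}$. By the choice of $\phi_0$ and Corollary~\ref{cor:support}, we have $\cW_{\phi_0}=0$. So $\theta_{\phi_0}>0$ on the non-zero objects of $\cH_{\phi_0}$. But $\theta_{\phi_0}=-\theta_{\phi_0+1}\le0$ on $\cH_{\phi_0+1}$. The torsion class is thus zero, and $\mathcal G_N=\cH_{\phi_0}$.

Put $\cP(\tau+n):=\cW_\tau[n]$ for $\tau\in(\phi_0,\phi_0+1]$ and $n\in\bZ$. Since $\cH_{\phi_0}$ is the heart of a bounded t-structure, we have shown that $(Z_P,\cP)$ is a stability condition, with $\cP(>\tau)=\cU_\tau$. The support property is Corollary~\ref{cor:support}.

If $[\tau-\epsilon,\tau+\epsilon]\subset J_l$, then both $\cP(>\tau\pm\epsilon)$ lie between the aisles of $\cA_l[1]$ and $\cA_l$. Hence $\cA_l\subset\cP(\tau-1+\epsilon,\tau+1-\epsilon]$. This proves (1).

By Lemma~\ref{lem:adapted}, the result does not depend on the choices made. Choosing $J_l\supset[\phi-\epsilon,\phi+\epsilon]$ gives (2). If $0<|\phi'-\phi|<1$, we can arrange that $\phi'$ is interior to some $J_{l'}$ with $\xi_{l'}=\xi'$. This gives (3) in that case, and the general case follows by iteration.
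\end{proof}

\subsection{Continuation over all differentials}

\begin{prop}\label{prop:chart}
Let $U\subset B_m$ be a ball on which $\phi$ is regular. Let $\xi$ be regular, and let $\cA$ be marked by $(P,\phi,\xi)$ for one, hence every, $P\in U$. Then for each $P\in U$ there is a unique $\sigma_\cA(P)\in\Stab(\cD)$ with central charge $Z_P$ which is adapted to $(\cA,\phi)$. The map $\sigma_\cA$ is holomorphic.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:basis}(2), the marking is constant on $U$. Fix $P\in U$. There is $\epsilon\in(0,1/8)$ such that Proposition~\ref{prop:generic}(2) holds with this $\epsilon$ for all generic $P'$ near $P$. The support constants of the stability conditions of these $P'$ are uniformly bounded.

By Lemma~\ref{lem:generic} we can take $P'$ arbitrarily close to $P$. The deformation theorem then gives a stability condition with central charge $Z_P$ whose slicing is at distance less than $\epsilon/2$ from that of $P'$. It is adapted to $(\cA,\phi)$.

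Uniqueness is Lemma~\ref{lem:adapted}. Since being adapted is an open condition, $\sigma_\cA$ is locally the composite of $P\mapsto Z_P$ with a local inverse of $\pi$.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{intro:main}]
Start with the marked heart of Lemma~\ref{lem:base}. It gives an isomorphism $K(\cD)\cong H$ respecting the forms, and a lift $\sigma_\cA$ of the period map near the base point. We show that this lift continues along every path in $B_m$.

Cover the path by a chain of balls, each with a pair $(\phi,\xi)$ as in Proposition~\ref{prop:chart}. Suppose that the lift is $\sigma_\cA$ on a ball $U$, and let $U'$ be the next ball, with pair $(\phi',\xi')$. At a generic $P\in U\cap U'$, Proposition~\ref{prop:generic}(3) gives a heart $\cA'$, with the same marking, such that $\sigma_{\cA'}(P)=\sigma_\cA(P)$. The two lifts then agree on the connected set $U\cap U'$.

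Since $\pi$ is a local homeomorphism of Hausdorff spaces, the monodromy theorem gives a lift $\sigma$ on $\widetilde B_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:objects}]
(2) By the preceding proof, $\sigma=\sigma_\cA$ near $P$ for a heart $\cA$ marked by $(P,\phi,\xi)$. Apply Lemma~\ref{lem:adapted} and Theorem~\ref{thm:positive}.

(1) Suppose first that $P$ is generic. Let $\phi$ be a phase with $\theta_\phi(\alpha\otimes\kappa)=0$. Extend $\kappa$ beyond an endpoint $z$ by a straight ray, making the angle $\pi$ on one side. This ray is singular, so it meets no other zero.

For $\tau$ slightly larger than $\phi$, let $v$ be the singular ideal point close to the end of this ray. Then $z$ is joined to $v$ by a straight ray. The other endpoint of $\kappa$ is either joined to $v$ by the neighboring straight ray, or is reached from $v$ through $\kappa$. In both cases the proof of Proposition~\ref{prop:pitman} shows that $\pm\alpha\otimes\kappa$ is one of the classes $e_{i,j}$ at $v$.

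So it is the class of a simple object $S$ of a heart obtained by $\theta_\tau$-tilts from a marked heart in the proof of Proposition~\ref{prop:generic}. This heart is the same for all $\tau$ slightly larger than $\phi$. By Lemma~\ref{lem:tilt}, one of $S$ and $S[1]$ lies in $\cP(\tau,\tau+1]$ for all these $\tau$, hence in $\cP(\phi,\phi+1]$. Since $\theta_\phi(S)=0$, it is semistable of phase $\phi+1$. A shift of it has class $\alpha\otimes\kappa$.

For general $P$, the saddle connection $\kappa$ persists for nearby generic $P'$. Let $X$ be $\sigma(P')$-semistable of class $\alpha\otimes\kappa$. As $P'\to P$, the phases of its Harder--Narasimhan factors for $\sigma(P)$ lie in an arbitrarily short interval. Their masses are therefore bounded, so their classes lie in a fixed finite set by the support property. Hence $X$ is $\sigma(P)$-semistable once $P'$ is close enough to $P$.
\end{proof}

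\subsection{The image is a connected component}

\begin{proof}[Proof of the second part of Theorem~\ref{intro:main}]
By Lemma~\ref{lem:period}, the map $\sigma\colon\widetilde B_m\to\pi^{-1}(E)$ is a local biholomorphism. It suffices to show that it lifts piecewise smooth paths. Let $\sigma_t$, $0\le t\le1$, be such a path, lifted to $P_t$ for $t<1$. We must show that $P_t$ converges as $t\to1$.

The support property holds uniformly along the path. So there is a constant $C$ with $|\dot Z_t(X)|\le C|Z_t(X)|$ for every $\sigma_t$-semistable $X$. By Theorem~\ref{intro:objects}(1), the period $w_\kappa=\int_\kappa dw$ of every saddle connection of $P_t$ satisfies
\begin{equation}\label{eq:speed}
|\dot w_\kappa|\le C|w_\kappa| .
\end{equation}

The distance between two zeros is a sum of lengths of saddle connections. Hence its logarithm is $C$-Lipschitz in $t$, and all these distances stay bounded above and away from zero. As functions of the $m$ roots, the distances are continuous, are homogeneous of positive degree, and vanish only when two roots coincide. Since the roots sum to zero, $P_t$ stays in a compact subset of $B_m$.

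Near any point of $B_m$, the periods of a spanning tree of saddle connections are local coordinates, by Lemma~\ref{lem:period}. By compactness and \eqref{eq:speed}, the path $P_t$ has bounded speed in $B_m$. So it converges in $B_m$, and hence in $\widetilde B_m$.
\end{proof}

\begin{thebibliography}{KNPS}

\bibitem[BKT]{BKT} P. Baumann, J. Kamnitzer and P. Tingley, \emph{Affine Mirkovi\'c--Vilonen polytopes}, Publ. Math. IH\'ES \textbf{120} (2014).

\bibitem[BMS]{BMS} A. Bayer, E. Macr\`i and P. Stellari, \emph{The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds}, Invent. Math. \textbf{206} (2016).

\bibitem[BBO]{BBO} P. Biane, P. Bougerol and N. O'Connell, \emph{Littelmann paths and Brownian paths}, Duke Math. J. \textbf{130} (2005).

\bibitem[Br07]{Br07} T. Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. \textbf{166} (2007).

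\bibitem[Br17]{Br17} T. Bridgeland, \emph{Scattering diagrams, Hall algebras and stability conditions}, Algebr. Geom. \textbf{4} (2017).

\bibitem[BQS]{BQS} T. Bridgeland, Y. Qiu and T. Sutherland, \emph{Stability conditions and the $A_2$ quiver}, Adv. Math. \textbf{365} (2020).

\bibitem[BS]{BS} T. Bridgeland and I. Smith, \emph{Quadratic differentials as stability conditions}, Publ. Math. IH\'ES \textbf{121} (2015).

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CNV]{CNV} S. Cecotti, A. Neitzke and C. Vafa, \emph{R-twisting and 4d/2d correspondences}, arXiv:1006.3435.

\bibitem[DWZ]{DWZ} H. Derksen, J. Weyman and A. Zelevinsky, \emph{Quivers with potentials and their representations I: Mutations}, Selecta Math. \textbf{14} (2008).

\bibitem[EL]{EL} N. Early and T. Lam, \emph{Scaffolds for higher tropical Grassmannians: Foundations}, arXiv:2604.25211.

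\bibitem[FKK]{FKK} B. Fontaine, J. Kamnitzer and G. Kuperberg, \emph{Buildings, spiders, and geometric Satake}, Compos. Math. \textbf{149} (2013).

\bibitem[Fr]{Fr} C. Fraser, \emph{Braid group symmetries of Grassmannian cluster algebras}, Selecta Math. \textbf{26} (2020).

\bibitem[GMN]{GMN} D. Gaiotto, G. Moore and A. Neitzke, \emph{Spectral networks}, Ann. Henri Poincar\'e \textbf{14} (2013).

\bibitem[G+]{Wild} D. Galakhov, P. Longhi, T. Mainiero, G. Moore and A. Neitzke, \emph{Wild wall crossing and BPS giants}, J. High Energy Phys. (2013), no.~11.

\bibitem[GL]{GL} S. Gaussent and P. Littelmann, \emph{LS galleries, the path model, and MV cycles}, Duke Math. J. \textbf{127} (2005).

\bibitem[HKS]{HKS} F. Haiden, L. Katzarkov and C. Simpson, \emph{Spectral networks and stability conditions for Fukaya categories with coefficients}, arXiv:2112.13623.

\bibitem[Hu]{Hu} J. Humphreys, \emph{Reflection groups and Coxeter groups}, Cambridge Univ. Press, 1990.

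\bibitem[Ike]{Ik} A. Ikeda, \emph{Stability conditions on $\mathrm{CY}_N$ categories associated to $A_n$-quivers and period maps}, Math. Ann. \textbf{367} (2017).

\bibitem[IK]{IK} T. Ishibashi and S. Kano, \emph{Unbounded $\mathfrak{sl}_3$-laminations and their shear coordinates}, arXiv:2204.08947.

\bibitem[IY]{IY} T. Ishibashi and W. Yuasa, \emph{Skein and cluster algebras of unpunctured surfaces for $\mathfrak{sl}_3$}, Math. Z. \textbf{303} (2023); arXiv:2101.00643.

\bibitem[KNPS]{KNPS} L. Katzarkov, A. Noll, P. Pandit and C. Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. \textbf{336} (2015).

\bibitem[KY]{KY} B. Keller and D. Yang, \emph{Derived equivalences from mutations of quivers with potential}, Adv. Math. \textbf{226} (2011).

\bibitem[Ki]{Ki} A. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. \textbf{45} (1994).

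\bibitem[KS]{KS14} M. Kontsevich and Y. Soibelman, \emph{Wall-crossing structures in Donaldson--Thomas invariants, integrable systems and mirror symmetry}, arXiv:1303.3253.

\bibitem[LTW]{LTW} J. Loftin, A. Tamburelli and M. Wolf, \emph{Limits of cubic differentials and buildings}, arXiv:2208.07532.

\bibitem[Na]{Na} K. Nagao, \emph{Donaldson--Thomas theory and cluster algebras}, Duke Math. J. \textbf{162} (2013).

\bibitem[Ne]{Ne} A. Neitzke, \emph{Integral iterations for harmonic maps}, arXiv:1704.01522.

\bibitem[Pa]{Pa} A. Parreau, \emph{Invariant weakly convex cocompact subspaces for surface groups in $A_2$-buildings}, Trans. Amer. Math. Soc. \textbf{375} (2022).

\bibitem[SW]{SW} L. Shen and D. Weng, \emph{Cluster structures on double Bott--Samelson cells}, Forum Math. Sigma \textbf{9} (2021).

\bibitem[Sm]{Sm} I. Smith, \emph{Floer theory of higher rank quiver $3$-folds}, Comm. Math. Phys. \textbf{388} (2021).

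\end{thebibliography}

\end{document}
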